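\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Link}{\mathbf{Link}}
\DeclareMathOperator{\CKh}{CKh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title{The flip map and higher naturality of Khovanov homology}
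\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the Khovanov complex over $\Z[H,T]$ to an $(\infty,1)$-functor on links in oriented $3$-spheres and their cobordisms. For this functor, the algebraic and topological identifications of Khovanov complexes agree to all orders. This strengthens the theorem of Chen and Yang on the flip map from a single homotopy over $\FF_2$ to a coherent statement over the integers. As a corollary, we prove their conjecture that the transvergent and intravergent diagrams of a strongly invertible knot have quasi-isomorphic Borel complexes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The flip symmetry and higher naturality}

Turning a link diagram $D$ over produces another diagram $D^*$ of the same link. Their Khovanov complexes \cite{Kho00} can be compared algebraically, by the map $\eta$ that matches circles in corresponding resolutions. They can also be compared topologically, by the map $R$ from $D^*$ to $D$ given by Reidemeister moves that follow the rotation. Chen and Yang \cite[Theorem 1.4]{CY} proved that over $\FF_2$ the \emph{flip map} $\kappa=R\circ\eta$ is chain homotopic to the identity.

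One homotopy is not enough to compare equivariant theories, which involve homotopies of every order. Chen and Yang point out that such a comparison appears to need Khovanov homology as an $(\infty,1)$-functor \cite[Section 6]{CY}. We construct this functor and prove the flip theorem for it.

We work with the universal Khovanov complex $C(D)$ over $\Lambda=\Z[H,T]$, built from the algebra $\Lambda[x]/(x^2-Hx-T)$. Let $\cD(\Lambda)$ be the derived $\infty$-category of $\Lambda$. Let $\Link$ be the $\infty$-category of oriented links in oriented $3$-manifolds diffeomorphic to $S^3$, and oriented cobordisms between them; see Section \ref{sec:functor}. It records the spaces of cobordisms in $S^3\times I$, as well as the topological group of orientation-preserving diffeomorphisms of each pair $(S^3,L)$.

At each crossing of a diagram, a framed vertical segment joins the two strands. We call it a \emph{crossing chord}. An orientation-preserving diffeomorphism $g$ that carries the link and crossing chords of $D$ to those of $D'$ matches the two cubes of resolutions. It induces an \emph{algebraic identification} $\hat\eta_g\colon C(D)\to C(D')$ (Definition \ref{def:alg}). Over $\FF_2$ with $H=T=0$, this map just matches the circles.

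\begin{thm}\label{thm:main}
There is a functor of $\infty$-categories $\cK\colon\Link\to\cD(\Lambda)$ with the following properties.
\begin{enumerate}[i.]
\item Each diagram $D$ of a link $L$ determines an equivalence $C(D)\simeq\cK(L)$.
\item Under these equivalences, a cobordism presented by a movie induces the usual chain map, up to homotopy and an overall sign.
\item A diffeomorphism $g$ as above induces $\hat\eta_g$, and this holds coherently in families. That is, over any family of links equipped with a smooth family of sets of crossing chords, $\cK$ is naturally equivalent to the strict local system of the complexes $C(D)$, glued by algebraic identifications.
\end{enumerate}
\end{thm}

In the homotopy category, functoriality up to sign is due to Jacobsson, Khovanov and Bar-Natan \cite{Jac,Kho06a,BN}. The sign was fixed in \cite{CMW,Bla,San21}, among others. Morrison, Walker and Wedrich \cite{MWW} extended functoriality to $S^3$ and to unparametrized $3$-spheres. For braids, a homotopy coherent theory of Rouquier complexes was constructed in \cite{LMRSW}. A fully coherent version of link homology is conjectured in \cite[Conjecture 4.1]{Wed}; see also the introduction of \cite{RSWWZ}. Theorem \ref{thm:main} concerns closed links and Khovanov homology only, so it does not settle that conjecture in full.

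\subsection{Algebraic and topological identifications}

The first-order content of Theorem \ref{thm:main} is the following.

\begin{thm}\label{thm:algtop}
Let $(g_s)_{s\in[0,1]}$ be an isotopy of $S^3$ from the identity to a diffeomorphism $g$ that carries the link and crossing chords of $D$ to those of $D'$. Then the map $C(D)\to C(D')$ induced by Reidemeister moves realizing the isotopy is chain homotopic to $\pm\hat\eta_g$.
\end{thm}

This applies to the flip, the half sweep-around, and the rolling of a braid, which are treated over $\FF_2$ in \cite[Theorems 1.4, 1.7, 1.8]{CY}. The integral case is left open there. To state the answer for the flip, let $\hat\sigma$ be the involution of $C(D)$ that applies $x\mapsto H-x$ on every circle, with the signs in (\ref{eq:sigma}); compare \cite{KS}.

\begin{cor}\label{cor:flip}
Over $\Z[H,T]$, the flip map is chain homotopic to $\pm\hat\sigma$. In particular, on the ordinary integral Khovanov complex of an $\ell$-component link, it is homotopic, up to an overall sign, to multiplication by $(-1)^{(q-\ell)/2}$ in quantum degree $q$.
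\end{cor}

\subsection{A corollary for strongly invertible knots}

Our construction also gives an honest action of all the symmetries of a link on a single complex. The symmetries need not be visible in any diagram; for example, they may act freely on $S^3$.

\begin{thm}\label{thm:action}
Let $G$ be the group of orientation-preserving diffeomorphisms of $S^3$ that carry an oriented link $L$ to itself or to its reverse. Then $G$ acts strictly on a bigraded complex $\cK(S^3,L)$. For each diagram $D$ of $L$, there is a quasi-isomorphism $C(D)\to\cK(S^3,L)$ that is equivariant for the subgroup preserving the crossing chords of $D$. It remains a quasi-isomorphism after any change of coefficients.
\end{thm}

A strongly invertible knot has \emph{transvergent} diagrams $D_t$, with the axis in the projection plane, and \emph{intravergent} diagrams $D_i$, with the axis perpendicular to it. The symmetry permutes the generators of the complexes $\CKh(D_t)$ and $\CKh(D_i)$ over $\FF_2$, giving involutions $\tau_t$ and $\tau_i$. These agree up to homotopy by \cite[Theorem 6.1]{CY}. The next result proves \cite[Conjecture 6.2]{CY}.

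\begin{thm}\label{thm:borel}
For a strongly invertible knot, $\CKh(D_t)$ and $\CKh(D_i)$ are isomorphic in the derived category of $\FF_2[\Z/2]$-modules. Consequently, the Borel complexes
\[\big(\CKh(D_\bullet)\otimes\FF_2[Q],\ d+Q(1+\tau_\bullet)\big),\qquad \bullet\in\{t,i\},\]
are quasi-isomorphic over $\FF_2[Q]$. The same holds for the Bar-Natan complexes over $\FF_2[H]$, with $\tau_i$ replaced by $\hat\sigma\tau_i$.
\end{thm}

Invariance of the transvergent Borel complex was proved by Borodzik, Dai, Mallick and Stoffregen \cite{BDMS} through equivariant Reidemeister moves, following Lobb and Watson \cite{LW}; see also \cite{San26}. Our argument does not use these moves.

\subsection{Strategy}

We forget the projection plane and remember only the crossing chords. Diagrams of a fixed link then form a poset under inclusion. Arcs in a $3$-manifold are generically disjoint, and we deduce that this poset is contractible. If $X\subset Y$ are two such sets of chords, then resolving the chords of $X$ turns the diagram $Y$ into a cube of diagrams of unlinks. Their homology lies in a single degree, so truncation relates the two Khovanov complexes by canonical chain maps. These maps compose strictly. The complex $\cK$ is the homotopy colimit over the poset, and sheafifying it takes care of families and cobordisms.

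Several ingredients have precedents. Adding and dropping crossings while keeping a cube of unlinks is an idea of Kronheimer and Mrowka \cite{KM}; see also \cite{BHL}. Rigidity arguments go back to \cite{Kho06a,BN}, and degree arguments on the cube appear in \cite{MWW,CY}. We fix signs by Lee's generators \cite{Lee}, as Sano does in \cite{San21}. Hendricks, Lipshitz and Sarkar \cite{HLS} use a homotopy colimit over choices to obtain group actions in Floer theory.

\subsection*{Outline of the paper}

Section \ref{sec:bg} fixes conventions. In Section \ref{sec:chords} we prove that the poset of diagrams is contractible, and in Section \ref{sec:complex} we construct $\cK$ for a single link and prove Theorem \ref{thm:action}. Theorem \ref{thm:main} is proved in Section \ref{sec:cob}. Sections \ref{sec:flip} and \ref{sec:si} treat the flip map and strongly invertible knots. Section \ref{sec:disc} lists what remains open.

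\section{Background}\label{sec:bg}

\subsection{Conventions for Khovanov homology}

Let $A=\Lambda[x]/(x^2-Hx-T)$ and write $\bar x=H-x$. This is a Frobenius algebra with
\[\Delta(1)=x\otimes1+1\otimes x-H,\qquad \varepsilon(1)=0,\qquad\varepsilon(x)=1.\]
The element $1$ has quantum degree $1$, and multiplication by $x$, $H$, $T$ has degree $-2$, $-2$, $-4$. For an oriented diagram $D$ with ordered crossings, $C(D)=\bigoplus_u A^{\otimes |D_u|}$ is the usual complex, where $|D_u|$ is the number of circles in the resolution $D_u$. The summand at $u$ has homological degree $|u|-n_-$ and quantum shift $|u|+n_+-2n_-$. We denote the oriented resolution by $o$.

A point $p$ of $D$ away from the crossings defines a chain map $x_p$, multiplication by $x$ on the circle through $p$. We use the following facts; see \cite{BN,Kho06b} for the first two.

\begin{enumerate}[(K1)]
\item A Reidemeister move in a disk induces a bigraded homotopy equivalence. It is obtained from an equivalence of tangle complexes in the disk by gluing with the identity outside. In particular, it commutes with $x_p$ for $p$ outside the disk.
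\item Movies of isotopic cobordisms in $\RR^3\times I$ induce homotopic maps, up to sign.
\item If $p$ and $p'$ lie on one strand, on opposite sides of a crossing, then $x_p\simeq\bar x_{p'}$. The homotopy is the reverse saddle at that crossing, since the composite of the two saddles is $x_p+x_{p'}-H$.
\end{enumerate}
We need (K2) only to compare our maps with the usual ones.

Choose a checkerboard coloring of $D$; by default, the unbounded region is white. Put $y_p=x_p$ if the region to the left of $p$ is black, and $y_p=\bar x_p$ otherwise. Then (K3) says that $y_p\simeq y_{p'}$. If two arcs containing $p$ and $p'$ are joined by a smoothing, then on that resolution
\begin{equation}\label{eq:rule}
y_p=y_{p'}\ \text{ if the smoothing is oriented},\qquad y_p=\bar y_{p'}\ \text{ if it is not}.
\end{equation}

Let $\tilde\Lambda=\Z[\alpha,\beta,\delta^{-1}]$, where $\delta=\alpha-\beta$, $H=\alpha+\beta$ and $T=-\alpha\beta$. This ring is flat over $\Lambda$, and its units are the elements $\pm\delta^j$. On $C(D)\otimes\tilde\Lambda$, the commuting operators $y_p$ are diagonalizable with eigenvalues $\alpha$ and $\beta$. Their common $\alpha$-eigenspace is a direct summand of the complex. By (\ref{eq:rule}) it lies over $o$, and it is free of rank one on the \emph{Lee generator}
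\[\fs=\bigotimes_{\text{circles of }D_o}(y-\beta)/\delta.\]

\subsection{Unlinks}

\begin{lem}\label{lem:unlink}
If $D$ is a diagram of the $k$-component unlink, then $C(D)$ is homotopy equivalent to $A^{\otimes k}$, placed in homological degree $0$. On homology, $x_p$ acts as $x_i$ or $\bar x_i$ when $p$ lies on the $i$-th component.
\end{lem}

\begin{proof}
Remove the crossings by Reidemeister moves. Each component has a point outside the disk of any given move, so (K1) and (K3) apply at every step.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $s$ be the map of a saddle, birth or death between crossingless diagrams that agree outside a disk. Let $f$ be a homogeneous $\Lambda$-linear map with the same source and target, commuting with $x_p$ for all $p$ outside the disk.
\begin{enumerate}[i.]
\item For a saddle, $f=\lambda s$, where $\lambda\in A^{\otimes k}$ is homogeneous and acts on the side with fewer circles.
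\item In every case, if $f$ and $s$ have the same degree, then $f\in\Z s$.
\end{enumerate}
\end{lem}

\begin{proof}
For a saddle or a birth, $f$ is determined by $f(1)$. For a split, $f(1)$ is also killed by $x_1-x_2$, where the indices label the two new circles. The annihilator of $x_1-x_2$ in $A\otimes A$ is $\Delta(A)$. This proves i. The top degree part of $A^{\otimes k}$ is $\Z\cdot1$, which gives ii for saddles and births. For a death, $f$ is determined by $f(1\otimes1)$ and $f(1\otimes x)$, where the second factor is the dying circle. By degree, the first is zero and the second is an integer.
\end{proof}

\section{The poset of diagrams}\label{sec:chords}

Let $L$ be an oriented link in an oriented $3$-manifold $M$ diffeomorphic to $S^3$.

\begin{defn}
A \emph{chord} is a smooth embedded arc $c\subset M$ with a framing. The arc meets $L$ exactly in its endpoints and is not tangent to $L$ there. The framing is a homotopy class, rel endpoints, of line fields in the normal bundle of $c$ that agree with $TL$ at the endpoints. A \emph{system} is a finite set of disjoint chords.
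\end{defn}

The framing determines a thin band with core $c$, attached to $L$, up to isotopy. The \emph{$0$-resolution} of $c$ is surgery along this band. The \emph{$1$-resolution} is surgery along the band with an extra left-handed half twist. Exactly one of them respects the orientation of $L$, and $c$ is \emph{positive} if it is the $0$-resolution. For a system $X$ and $u\in\{0,1\}^X$, we obtain a link $L_u$, well defined up to isotopy.

A \emph{projection} is an orientation-preserving diffeomorphism $M\to\RR^3\cup\{\infty\}$ that takes $L$ to a link in $\RR^3$ whose vertical projection is generic. The \emph{crossing chord} at a crossing is the vertical segment between the two strands. It is framed by the line field that, going up, turns counterclockwise through an angle in $(0,\pi)$. Its resolutions and its sign are the usual ones of the crossing.

\begin{defn}
A system is \emph{planar} if it is the set of all crossing chords of some projection. Let $\cP(M,L)$ be the set of planar systems, with no topology, ordered by inclusion.
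\end{defn}

Chords are not taken up to isotopy, and an inclusion $X\subset Y$ of planar systems imposes no relation between their projections.

Given a chord $c$, choose a band $[-1,1]\times[0,1]\to M$ that realizes its framing, with core $c=\{0\}\times[0,1]$. Let $c'$ be the arc $\{\frac14\}\times[0,1]$, framed by the band plus a right-handed half twist. Let $c''$ be the arc $\{\frac12\}\times[0,1]$, framed by the band.

\begin{lem}\label{lem:moves}\leavevmode
\begin{enumerate}[i.]
\item A system that is isotopic through systems to a planar one is planar.
\item Every system is contained in a planar system.
\item If $X$ is planar and the bands of its chords are disjoint, then $X^+=X\cup\{c',c'':c\in X\}$ and $X''=\{c'':c\in X\}$ are planar.
\end{enumerate}
\end{lem}

\begin{proof}
For i, extend the isotopy to an ambient isotopy that preserves $L$ setwise, and compose with the projection.

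For ii, note that each chord has a ball neighborhood diffeomorphic to that of a standard crossing chord, respecting $L$, the framing, and the orientation of $M$. By the disk theorem, some orientation-preserving diffeomorphism $M\to S^3$ carries these balls to standard ones over distinct points of the plane. Put the rest of $L$ in general position. The given chords are among the crossing chords of the result.

For iii, $X''$ is isotopic to $X$. For $X^+$, fix a projection with crossing chords $X$. Bands with the same core and framing are isotopic, up to reversing the parameters. So by i, we may assume that in local coordinates compatible with the projection each band is $(s,z)\mapsto(s,zs,z)$. Let $f$ be a function with $f(s)=s$ for $|s|\geq\frac34$ whose zeros are $0,\frac14,\frac12$, all simple. A local isotopy carries the band to $(s,z)\mapsto(s,zf(s),z)$; on the diagram this is a Reidemeister II move. Now $c$, $c'$ and $c''$ are the vertical segments at the three crossings. The signs of $f'$ there are $+,-,+$. Thus the crossing framing is the band framing for $c$ and $c''$, and has an extra right-handed half twist for $c'$.
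\end{proof}

\begin{prop}\label{prop:contractible}
The poset $\cP(M,L)$ is contractible.
\end{prop}

\begin{proof}
It is nonempty, so it suffices to show that the inclusion of each finite subposet $P$ is null-homotopic. Finitely many chords occur in members of $P$, and chords from different members may intersect. Choose a band for each, so thin that disjoint chords have disjoint bands. Then $X^+$ and $X''$ are planar for every $X\in P$.

Perturb the chords $c''$, letting their endpoints slide along $L$, so that they become pairwise disjoint. This is possible because they are arcs in a $3$-manifold. If the perturbation is small, all $X^+$ and $X''$ remain planar by Lemma \ref{lem:moves}.i. By Lemma \ref{lem:moves}.ii, one planar system $Y$ contains all the $c''$. Now
\[X\subset X^+\supset X''\subset Y\]
is a zigzag of order-preserving maps $P\to\cP(M,L)$ from the inclusion to a constant map. Comparable maps of posets are homotopic.
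\end{proof}

\section{The canonical Khovanov complex}\label{sec:complex}

\subsection{Dropping crossings}

A \emph{marking} of a planar system $X$ consists of a projection with crossing chords $X$, a checkerboard coloring, and an ordering of $X$. A marked system has a Khovanov complex $C(X)$, with operators $y_p$ and Lee generator $\fs_X$.

Let $X\subset Y$ be planar systems with unrelated markings. Write the differential of $C(Y)$ as $d_X+d_{Y/X}$, according to whether the changing crossing lies in $X$ or not. Let $h_{Y/X}$ be the number of $1$-resolutions in $Y\setminus X$ minus the number of negative chords in $Y\setminus X$. Put
\[E(Y/X)=H\big(C(Y),d_{Y/X}\big)=\bigoplus_{u\in\{0,1\}^X}E_u,\]
with the differential induced by $d_X$. A \emph{cube isomorphism} is an isomorphism of complexes that preserves $u$ and the quantum grading and commutes with the operators $y_p$. The following is the key lemma.

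\begin{lem}\label{lem:key}
The complex $E(Y/X)$ is concentrated in $h_{Y/X}=0$. There are exactly two cube isomorphisms $E(Y/X)\to C(X)$, and they differ by a sign. Exactly one of them, denoted $\theta$, satisfies $\theta[\fs_Y]=\delta^j\fs_X$ for some $j\in\Z$.
\end{lem}

\begin{proof}
\emph{Vertices.} Up to shifts, $E_u$ is the Khovanov homology of a diagram of $L_u$, obtained from the projection for $Y$. The projection for $X$ shows that $L_u$ is an unlink. By (K3), the action of $y_p$ on $E_u$ depends only on the component of $L\setminus\bigcup X$ containing $p$. These operators satisfy (\ref{eq:rule}) at the chords of $X$, and this rule does not depend on the projection. Hence $E_u$ and $C(X)_u$ are modules over the same algebra, isomorphic to $A^{\otimes|L_u|}$. By Lemma \ref{lem:unlink}, both are free of rank one, and $E_u$ lies in a single degree $h_{Y/X}$. Choose homogeneous module isomorphisms $\theta_u\colon E_u\to C(X)_u$. Each is unique up to sign, but might shift the gradings.

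\emph{Edges.} Let $u\to u'$ be an edge that changes a chord $c\in X$. Let $f\colon E_u\to E_{u'}$ and $s\colon C(X)_u\to C(X)_{u'}$ be the two edge maps. The numbers of components of $L_u$ and $L_{u'}$ are $k$ and $k+1$, in some order. By Lemma \ref{lem:rigid}, $\theta_{u'}f\theta_u^{-1}=\lambda s$ for a homogeneous $\lambda\in A^{\otimes k}$.

Up to shifts, the cone of $f$ is homotopy equivalent to the Khovanov complex of the link obtained by resolving $X\setminus\{c\}$ according to $u$. The projection for $X$ gives this link a diagram with one crossing, so it is a $k$-component unlink. Set $H=T=0$ and reduce modulo a prime $r$. Counting the dimension of the homology of the cone gives
\[2^k=2^k+2^{k+1}-2\rank f,\]
so $f$ has rank $2^k$. Thus $\lambda$ is a unit in $(\FF_r[x]/x^2)^{\otimes k}$. Being homogeneous, $\lambda$ is an integer prime to $r$. This holds for every $r$, so $\lambda=\pm1$.

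\emph{Gradings.} The maps $f$ and $s$ are nonzero and preserve the gradings, so the shift of $\theta_u$ is independent of $u$. At $u=o$, the unlink $L_o$ inherits an orientation and the chords of $Y\setminus X$ keep their signs. Both $E_o$ and $C(X)_o$ are then the Khovanov homology of $L_o$, shifted in quantum degree by $n_+(X)-n_-(X)$. So the shift is zero, and $E(Y/X)$ lies in $h_{Y/X}=0$.

\emph{Signs.} The squares of both cubes anticommute, and a composite of two consecutive edge maps of $C(X)$ is nonzero. So the signs $\lambda$ form a $1$-cocycle on the cube. It is a coboundary, and changing the signs of the $\theta_u$ gives a cube isomorphism. A cube automorphism of $C(X)$ is $\pm1$ at each vertex, and the sign is constant because the edge maps are nonzero.

Finally, $\fs_Y$ spans a direct summand of $(C(Y)\otimes\tilde\Lambda,d_{Y/X})$ on which every $y_p$ equals $\alpha$. A cube isomorphism therefore carries $[\fs_Y]$ to a generator of a nonzero direct summand of $\tilde\Lambda\fs_X$, that is, to $\pm\delta^j\fs_X$.
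\end{proof}

Taking $Y=X$ gives a canonical isomorphism between the complexes of any two markings of $X$. It preserves $\fs_X$, since $j=0$ by degree. By uniqueness, these isomorphisms are closed under composition and are compatible with all the maps $\theta$. We use them to regard $C(X)$ as depending only on $(M,L,X)$.

\begin{defn}\label{def:alg}
Let $g\colon(M,L)\to(M',L')$ be a diffeomorphism preserving both orientations. The \emph{algebraic identification} $\hat\eta_g\colon C(X)\to C(gX)$ is given by transporting markings along $g$. For given markings on both sides, it is the unique bigraded isomorphism that matches corresponding resolutions, intertwines $y_p$ with $y_{g(p)}$, and preserves $\fs$.
\end{defn}

On each resolution, $\hat\eta_g$ matches the circles, up to a sign and the substitution $x\mapsto\bar x$ on some of them.

\subsection{A homotopy colimit}

For $X\subset Y$, let $\tau_XC(Y)\subset C(Y)$ be the sum of the part with $h_{Y/X}<0$ and the $d_{Y/X}$-cycles with $h_{Y/X}=0$. This is a subcomplex. Passing to homology classes and applying $\theta$ gives a chain map
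\[\pi_{YX}\colon\tau_XC(Y)\to C(X).\]
For a chain $\bX=(X_0\subsetneq\dots\subsetneq X_n)$ of planar systems, put
\[C(\bX)=\bigcap_{i\le n}\tau_{X_i}C(X_n).\]
Let $\bX_i$ be the chain with $X_i$ omitted. Define $\partial_i\colon C(\bX)\to C(\bX_i)$ to be the inclusion for $i<n$, and the restriction of $\pi_{X_nX_{n-1}}$ for $i=n$. The latter lands in $C(\bX_n)$ because, for each $i<n$, it preserves the relative degree over $X_i$ and intertwines $d_{X_n/X_i}$ with $d_{X_{n-1}/X_i}$.

\begin{lem}\label{lem:faces}
Each $C(\bX)$ is a bounded complex of finitely generated projective $\Lambda$-modules. The maps $\partial_i$ are homotopy equivalences and satisfy the simplicial identities.
\end{lem}

\begin{proof}
Let $B_i=\bigcap_{j\geq i}\tau_{X_j}C(X_n)$. We show by descending induction that $B_i$ is finitely generated and projective, and that $B_i\subset C(X_n)$ is a quasi-isomorphism for $d_{X_n/X_i}$. This is clear for $i=n$.

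Assume it for $i$. The subcomplex $B_i$ splits over the resolutions of $X_i$. Filtering by the number of $1$-resolutions in $X_i\setminus X_{i-1}$ shows that the inclusion is also a quasi-isomorphism for $d_{X_n/X_{i-1}}$. By Lemma \ref{lem:key}, the homology of $B_i$ for this differential lies in degree $0$. Now $B_{i-1}$ is the truncation of $B_i$ in degrees $\leq0$, so $B_{i-1}\subset B_i$ is a quasi-isomorphism. It is also a direct summand as a module, because $B_i$ is bounded, projective, and exact in positive degrees. This completes the induction.

One more filtration shows that $C(\bX)\subset C(X_n)$ and $\pi_{X_nX_{n-1}}$ are quasi-isomorphisms for the total differential. Hence so are all the $\partial_i$. They are homotopy equivalences because the complexes are bounded and projective.

The only simplicial identity that is not immediate is
\[\pi_{YX}\circ\pi_{ZY}=\pi_{ZX}\quad\text{on }\tau_XC(Z)\cap\tau_YC(Z),\qquad X\subset Y\subset Z.\]
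The maps $C(Z)\supset\tau_YC(Z)\to C(Y)$ are quasi-isomorphisms over each resolution of $X$, and commute with the $y_p$. So they induce a cube isomorphism $E(Z/X)\to E(Y/X)$, which sends $[\fs_Z]$ to $\delta^j[\fs_Y]$ for some $j$. By the uniqueness in Lemma \ref{lem:key}, its composite with $\theta\colon E(Y/X)\to C(X)$ is $\theta\colon E(Z/X)\to C(X)$. This is the required identity.
\end{proof}

\begin{con}\label{con:K}
Define
\[\cK(M,L)=\bigoplus_{n\geq0}\ \bigoplus_{\bX=(X_0\subsetneq\dots\subsetneq X_n)}C(\bX)[n],\]
with differential $(-1)^nd+\sum_i(-1)^i\partial_i$ on the terms of length $n$. The chains of length zero give chain maps $\iota_X\colon C(X)\to\cK(M,L)$.
\end{con}

\begin{prop}\label{prop:iota}
Each $\iota_X$ is a quasi-isomorphism, and remains one after any base change. For $X\subset Y$, the maps $\iota_Y$ and $\iota_X\pi_{YX}$ are homotopic on $\tau_XC(Y)$.
\end{prop}

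\begin{proof}
Filter $\cK(M,L)$ by $n$. The filtration is exhaustive and bounded below. By Lemma \ref{lem:faces}, the groups $H(C(\bX))$ form a local system on the order complex of $\cP(M,L)$, and the $E^1$ page is the simplicial chain complex with these coefficients. By Proposition \ref{prop:contractible}, the $E^2$ page is concentrated in $n=0$, and the homology at any vertex maps isomorphically onto it. The $\partial_i$ remain homotopy equivalences after base change, so the same argument applies then. The summand of the chain $X\subsetneq Y$ provides the last homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
Construction \ref{con:K} involves no choices. So $\cK(M,L)$ is strictly functorial for diffeomorphisms $g$ that preserve both orientations, and $\cK(g)\iota_X=\iota_{gX}\hat\eta_g$.

Reversing both the orientation of $L$ and the checkerboard coloring changes neither $C(X)$, nor the $y_p$, nor $\fs_X$. It therefore does not change the maps $\theta$. This gives a natural, involutive identification of $\cK(M,L)$ with $\cK(M,-L)$. It extends the action, and the definition of $\hat\eta_g$, to all of $G$. The remaining claims follow from Proposition \ref{prop:iota}.
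\end{proof}

\section{Families of cobordisms}\label{sec:cob}

\subsection{Planar systems in families}

A \emph{family} over a manifold $B$, possibly with corners, consists of the following data.
\begin{itemize}
\item An open set $Z\subset B\times\RR$, whose points we write as $z=(b,t)$.
\item A smooth bundle $W\to Z$ with oriented fibers $W_z$ diffeomorphic to $S^3$.
\item A submanifold $\Sigma\subset W$ of codimension two, closed as a subset, such that $\Sigma\to B$ is a submersion with oriented fibers $\Sigma_b$.
\end{itemize}
We require the function $t$ on each surface $\Sigma_b$ to have isolated critical points, which may be degenerate. Germs with non-isolated critical points have infinite codimension. So by jet transversality, this requirement does not change the weak homotopy type of a space of cobordisms.

Put $L_z=\Sigma\cap W_z$, and call $z$ \emph{regular} if $L_z$ contains no critical point. The regular points form an open set. At $p\in L_z$, the space $T_p\Sigma\cap T_pW_z$ is the tangent line of $L_z$ if $p$ is not critical, and is a $2$-plane if $p$ is critical.

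Chords of $L_z$ are required to avoid the critical points. A \emph{projection} of $L_z$ is an orientation-preserving diffeomorphism $W_z\to\RR^3\cup\{\infty\}$, taking $L_z$ into $\RR^3$, that satisfies two conditions. First, none of the spaces $T_p\Sigma\cap T_pW_z$ contains the vertical direction. Second, the only multiple points of the vertical projection of $L_z$ are transverse double points of noncritical points. Planar systems are defined as before. A \emph{planar system over} an open set $U\subset Z$ is a smooth family $(X_z)_{z\in U}$ of planar systems.

\begin{lem}\label{lem:germs}
Let $z\in Z$.
\begin{enumerate}[i.]
\item If $X$ is a smooth family of systems near $z$ and $X_z$ is planar, then near $z$ there is a smooth family of projections with crossing chords $X$.
\item The poset of germs at $z$ of planar systems is contractible.
\end{enumerate}
\end{lem}

\begin{proof}
Extend a projection for $X_z$ to a local trivialization of $W$. By the first condition, the vertical projection $\Sigma\to\RR^2\times Z$ is an immersion near the compact set $L_z$. So nearby multiple points occur only near the crossings of $L_z$, and these persist uniquely by transversality. Thus we have projections over a neighborhood of $z$, whose crossing chords agree with $X$ at $z$. Near these chords $\Sigma\to Z$ is a submersion, and isotopy extension with parameters makes them agree with $X$ near $z$. This proves i.

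Lemma \ref{lem:moves} holds for $L_z$. Parts i and iii take place away from the critical points. For part ii, arrange in addition that the $2$-planes at the critical points are horizontal, and that no other point of $L_z$ lies above or below a critical point. The projection of $L_z$ is then injective over small disks around the images of these points. Outside the disks, ordinary general position applies.

Every chord of $L_z$ extends to a germ, and by i the planarity of a germ depends only on its value at $z$. So the proof of Proposition \ref{prop:contractible} applies to germs. For each germ $c$, construct $c'$ and $c''$ in $W_z$ and extend them arbitrarily, and do the same for the remaining chords of $Y$. Distinct germs with the same value at $z$ are simply treated as intersecting chords.
\end{proof}

Let $X$ be a planar system over a segment $J=\{b\}\times[t,t']$ with regular endpoints. Suppose first that it has a smooth family of markings over $J$. Each resolution $u$ of $X$ gives an embedded surface $\Sigma_u\subset\RR^2\times J$. Applying the TQFT to these surfaces gives a chain map $C(X_{(b,t)})\to C(X_{(b,t')})$ that preserves $u$.

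We normalize its sign. The surface $\Sigma_o$ is oriented, and the color to its left is constant on each component. If we insert the idempotent $(y-\beta)/\delta$ on every component, the resulting map sends $\fs$ to $\epsilon\delta^j\fs$, for some $\epsilon=\pm1$ and $j\in\Z$. Let $\phi_X$ be $\epsilon$ times the undecorated TQFT map. The sign $\epsilon$ is multiplicative under composition and depends only on the topology of the colored surface. Hence $\phi_X$ respects composition and is invariant under deformation.

\begin{lem}\label{lem:phi}
The map $\phi_X$ is independent of the markings. If $X\subset Y$ over $J$, then $\phi_Y$ preserves $\tau_XC(Y)$, and $\pi_{YX}\phi_Y=\phi_X\pi_{YX}$.
\end{lem}

\begin{proof}
The map $\phi_Y$ preserves resolutions, so it preserves the truncation and induces a map on $E(Y/X)$. Both remaining claims follow if we show that $\psi=\theta\phi_Y\theta^{-1}$ equals $\phi_X$, allowing $X=Y$ with different markings.

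A small perturbation of $\Sigma_b$ near its critical points changes neither map. So we may assume that $t$ is Morse with distinct critical values, and subdivide $J$. If there is no critical point, the claim follows from the uniqueness of $\theta$.

It remains to treat a single birth, death or saddle in a small ball. Both $\psi$ and $\phi_X$ preserve resolutions, have the same quantum degree, and commute with $y_p$ for $p$ outside the ball. By Lemma \ref{lem:rigid}, $\psi=\lambda_u\phi_X$ at each vertex $u$, with $\lambda_u\in\Z$. Both are chain maps, and the composite of $\phi_X$ with any edge map is nonzero, so $\lambda_u=\lambda$ is constant. By the normalizations of $\theta$, $\phi_X$ and $\phi_Y$, the $\fs$-components of $\psi(\fs)$ and of $\phi_X(\fs)$ both have the form $+\delta^j\fs$. Hence $\lambda=1$.
\end{proof}

By Lemma \ref{lem:germs}.i, any segment $J$ can be subdivided at regular points into segments that carry families of markings. Composition therefore defines $\phi_X$ in general. For a chain $\bX$ of planar systems over $J$, we obtain a map $\phi$ on $C(\bX)$ that commutes strictly with all the $\partial_i$.

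\subsection{The Khovanov sheaf}

Let $\bX$ be a chain of planar systems over $U$. The complexes $C(\bX_z)$ form a local system on the regular points of $U$. Define a complex of sheaves $\cC(\bX)$ on all of $U$ as follows. A section over $V$ is a locally constant section $s$ of this local system on the regular points of $V$, such that
\[s(b,t')=\phi\big(s(b,t)\big)\]
whenever $\{b\}\times[t,t']\subset V$ has regular endpoints. This condition is local, as one sees by subdividing the segment.

To compute the stalk at $(b,t)$, consider boxes $B'\times(t-\epsilon,t+\epsilon)$ with closure in $U$. Here $B'$ is a ball around $b$, and both $\{b\}\times[t-\epsilon,t)$ and $B'\times\{t-\epsilon\}$ are regular. Such boxes form a neighborhood basis. A section over a box is determined by its limiting value along the bottom face. Every value occurs, because $\phi$ respects composition and is invariant under deformation. Therefore
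\begin{equation}\label{eq:stalk}
\cC(\bX)_{(b,t)}=C\big(\bX_{(b,t-\epsilon)}\big)\quad\text{for small }\epsilon>0.
\end{equation}
Moreover, the restriction of $\cC(\bX)$ to a line $\{b\}\times\RR$ is locally constant on each interval $(c,c']$ whose interior is regular.

\begin{con}
Let $\cK$ be the complex of sheaves on $Z$ associated to the presheaf
\[U\longmapsto\bigoplus_{n\geq0}\ \bigoplus_{\bX=(X_0\subsetneq\dots\subsetneq X_n)\text{ over }U}\Gamma\big(U;\cC(\bX)\big)[n],\]
with the differential of Construction \ref{con:K}.
\end{con}

\begin{prop}\label{prop:sheaf}\leavevmode
\begin{enumerate}[i.]
\item For a planar system $X$ over $U$, the map $\iota_X\colon\cC(X)\to\cK|_U$ is a quasi-isomorphism.
\item Pulling back a family along a smooth map $f\colon B'\to B$ gives a quasi-isomorphism $(f\times1)^{-1}\cK\to\cK'$. These maps are strictly compatible with composition and with isomorphisms of families.
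\item Let $B=\Delta^k$, and let $t_0\leq t_1$ be smooth functions on $B$ such that $S=\{t_0(b)\leq t\leq t_1(b)\}$ lies in $Z$. If the graph of $t_0$ is regular, then the restriction map $R\Gamma(S;\cK)\to\cK_{(b,t_0(b))}$ is a quasi-isomorphism for every $b$.
\end{enumerate}
\end{prop}

\begin{proof}
The stalk $\cK_z$ is the sum of the complexes $\cC(\bX)_z[n]$ over chains of germs at $z$. Its face maps are homotopy equivalences by (\ref{eq:stalk}) and Lemma \ref{lem:faces}. The poset of germs is contractible by Lemma \ref{lem:germs}.ii. So the proof of Proposition \ref{prop:iota} gives i.

The map in ii is given by pulling back chains and sections. Every point has a neighborhood that carries a planar system $X$. There the map is compatible with $\iota_X$, and the pullback of $\cC(X)$ is $\cC(f^*X)$ by (\ref{eq:stalk}). So ii follows from i.

For iii, note that by i the cohomology sheaves of $\cK$ are bounded on the compact set $S$. Fix $b$. The critical values cut $(t_0(b),t_1(b)]$ into finitely many half-open intervals, on each of which these sheaves are constant. A constant sheaf on a half-open interval has no compactly supported cohomology. Hence restriction from $\{b\}\times[t_0(b),t_1(b)]$ to its initial point induces an isomorphism on hypercohomology. By proper base change for $S\to\Delta^k$, so does restriction from $S$ to the graph of $t_0$. This graph is contractible, and the cohomology sheaves are locally constant on it.
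\end{proof}

At a regular point $z$, evaluating germs gives a map $\cK_z\to\cK(W_z,L_z)$ that commutes with the maps $\iota_X$. It is therefore a quasi-isomorphism, natural for diffeomorphisms. Thus the sheaf extends Construction \ref{con:K}.

\subsection{The functor}\label{sec:functor}

We use the usual Segal space model for a cobordism category. Let $\cE$ be the following category. An object $e$ consists of integers $k,m\geq0$, smooth functions $t_0\leq\dots\leq t_m$ on $\Delta^k$, and a germ of a family over $\Delta^k$ along
\[S_e=\{(b,t):t_0(b)\leq t\leq t_m(b)\},\]
such that the graphs of the $t_i$ are regular. A morphism $e\to e'$ consists of order-preserving maps $[k]\to[k']$ and $[m]\to[m']$, together with an isomorphism from $e$ to the pullback of $e'$.

For fixed $m$, these objects form a simplicial groupoid in the variable $k$. Let $N_m$ be its realization. Then $\Link$ is the $\infty$-category presented by the simplicial space $N_\bullet$. Using only product bundles $S^3\times Z$ and identity isomorphisms gives the $\infty$-category of links in the standard $S^3$ and cobordisms in $S^3\times I$, which maps to $\Link$.

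We need Joyal's delocalization theorem \cite[Theorem 1.3]{Ste}, \cite[Section 7.3]{Cis}, in its first-vertex form. It states that the $\infty$-category presented by a simplicial set is the localization of the opposite of its category of simplices at the maps that preserve the first vertex. Both sides preserve homotopy colimits, so the same is true for simplicial spaces. Consequently, $\Link$ is the localization of $\cE^{\mathrm{op}}$ at the morphisms whose component $[m]\to[m']$ preserves $0$.

\begin{con}\label{con:functor}
Define $\cE^{\mathrm{op}}\to\cD(\Lambda)$ by $e\mapsto R\Gamma(S_e;\cK)$. By Proposition \ref{prop:sheaf}.ii, this is even a strict functor to chain complexes, if $R\Gamma$ is computed by the Godement resolution. By parts ii and iii of that proposition, it inverts every morphism that preserves $0$. It therefore induces a functor $\cK\colon\Link\to\cD(\Lambda)$.
\end{con}

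Explicitly, a single cobordism over $[t_0,t_1]$ is sent to the zigzag
\[\cK_{t_0}\xleftarrow{\ \simeq\ }R\Gamma([t_0,t_1];\cK)\longrightarrow\cK_{t_1}.\]
If the cobordism carries a planar system $X$, then $\iota_X$ identifies this morphism with $\phi_X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Property i is Proposition \ref{prop:sheaf}.i. So is property iii: for a family without critical points, $\cC(X)$ is the strict local system $z\mapsto C(X_z)$, and $\iota_X$ commutes with pullbacks and with isomorphisms of families.

For ii, we check the elementary moves. During a planar isotopy or a Morse move, the crossing chords form a planar system $X$. The induced map is $\phi_X$, which is the usual map up to sign.

Next consider an isotopy from $D$ to $D'$, supported over a disk $\Omega$ in which $D$ consists of arcs without crossings. Let $X$ and $Y$ be the crossing chords of $D$ and $D'$. The chords of $X$ stay fixed and form a planar system throughout, and $X\subset Y$ at the end. So our map is $\iota_Y^{-1}\iota_X$, where $C(X)=C(D)$.

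Order the chords of $X$ first. By (K1), the usual map $\rho\colon C(X)\to C(Y)$ preserves the resolutions of $X$ and is a homotopy equivalence over each of them. Its image consists of $d_{Y/X}$-cycles with $h_{Y/X}=0$. It commutes with $y_p$ for $p$ outside $\Omega$, and every component of $L\setminus\bigcup X$ contains such a point. Thus $\pi_{YX}\rho$ is a cube automorphism of $C(X)$, and equals $\pm1$ by Lemma \ref{lem:key}. Proposition \ref{prop:iota} now gives $\iota_Y\rho\simeq\pm\iota_X$. This covers the Reidemeister I and II moves and their inverses.

Finally, draw a Reidemeister III move as an isotopy between two $3$-strand braid words $w$ and $w'$, with the strands oriented arbitrarily. Consider isotopies through braids
\[w\cdot1\ \longrightarrow\ w\cdot w^{-1}\cdot w'\ \longleftarrow\ 1\cdot w',\]
each supported in the box labeled $1$. Both are of the kind just treated. Configuration spaces of the plane are aspherical, so the first isotopy followed by the reverse of the second is homotopic to the given move. Our maps are invariant under such homotopies, and the usual maps are invariant up to sign by (K2). Hence they agree up to sign.
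\end{proof}

\section{The flip map}\label{sec:flip}

\begin{proof}[Proof of Theorem \ref{thm:algtop}]
Let $X$ be the crossing chords of $D$. Then $g_s(X)$ is a planar system over the trace of the isotopy, with projections $g_s^{-1}$. In these markings $\phi$ is the identity. So $\cK$ assigns the map $\hat\eta_g$ to the trace. By Theorem \ref{thm:main}.ii, it also assigns the Reidemeister map, up to sign; if the trace meets $\infty$, we first perturb it. The complexes are bounded and free, so equality in the derived category is chain homotopy.
\end{proof}

Let $\sigma$ be the $\Lambda$-algebra automorphism $x\mapsto\bar x$ of $A$. It commutes with multiplication and satisfies $(\sigma\otimes\sigma)\Delta=-\Delta\sigma$. On the summand of $C(D)$ at $u$, define
\begin{equation}\label{eq:sigma}
\hat\sigma=(-1)^{\nu(u)}\sigma^{\otimes|D_u|},\qquad\nu(u)=\tfrac12\big(|u|+|D_u|-|o|-|D_o|\big).
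\end{equation}
The integer $\nu$ increases by one along a split and is unchanged along a merge. So $\hat\sigma$ is a chain map, and $\hat\sigma^2=1$.

\begin{proof}[Proof of Corollary \ref{cor:flip}]
Let $g$ be the rotation that takes $D$ to $D^*$, and order corresponding crossings in the same way. The rotation preserves vertical lines and the orientation of space, so it matches the crossing chords. It acts on the plane by a reflection, which exchanges left and right. Hence $y_p=x_p$ if and only if $y_{g(p)}=\bar x_{g(p)}$.

It follows that $\eta\hat\sigma$ intertwines $y_p$ with $y_{g(p)}$. It preserves $\fs$ because $\nu(o)=0$. So $\hat\eta_g=\eta\hat\sigma$, and Theorem \ref{thm:algtop} gives
\[\kappa=R\eta\simeq\pm(\eta\hat\sigma)^{-1}\eta=\pm\hat\sigma.\]

If $H=T=0$, then $\hat\sigma$ multiplies a generator at $u$ with $a$ factors of $x$ by $(-1)^{\nu(u)-a}$. This generator has quantum degree $q=|D_u|-2a+|u|+n_+-2n_-$. Thus $\nu(u)-a$ differs from $(q-\ell)/2$ by an integer that depends only on $D$.
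\end{proof}

Modulo $2$, this recovers \cite[Theorem 1.4 and Proposition 7.2]{CY}.

\begin{rem}
The half sweep-around isotopy between the two closures of a $1$-$1$ tangle fixes all crossing chords. The default colorings of the two closures are opposite near the tangle. The same computation therefore shows that the half sweep-around map of \cite[Section 5]{CY} is homotopic to $\pm\hat\sigma$ over $\Lambda$.
\end{rem}

\section{Strongly invertible knots}\label{sec:si}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
The diagrams $D_t$ and $D_i$ are projections of knots $K_t$ and $K_i$ that are invariant under rotations $g_t$ and $g_i$. They represent the same strongly invertible knot, so there is an orientation-preserving diffeomorphism $f$ of $S^3$ with $f(K_t)=K_i$ and $fg_t=g_if$. Both rotations preserve vertical lines and the orientation of space. Hence they preserve the respective systems of crossing chords, including those that meet the axis. Theorem \ref{thm:action} and the naturality of Construction \ref{con:K} give strictly $\Z/2$-equivariant quasi-isomorphisms
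\begin{equation}\label{eq:zigzag}
C(D_t)\longrightarrow\cK(S^3,K_t)\xrightarrow[\ \cong\ ]{\cK(f)}\cK(S^3,K_i)\longleftarrow C(D_i).
\end{equation}
They remain quasi-isomorphisms after any base change.

The involution on each end is the algebraic identification, which intertwines $y_p$ with $y_{g(p)}$. Both rotations preserve the default coloring and reverse the knot. The rotation $g_t$ reverses the orientation of the plane, so it preserves the color to the left of the knot, and its action intertwines $x_p$ with $x_{g_t(p)}$. The rotation $g_i$ preserves the orientation of the plane, so its action intertwines $x_p$ with $\bar x_{g_i(p)}$. Over $\FF_2[H]$ with $T=0$, the two involutions are therefore $\tau_t$ and $\hat\sigma\tau_i$. If also $H=0$, they are $\tau_t$ and $\tau_i$.

Let $F$ be the standard periodic free resolution of $\FF_2$ over $\FF_2[\Z/2]$. The functor $\Hom_{\FF_2[\Z/2]}(F,-)$ takes values in differential graded $\FF_2[Q]$-modules, where $Q$ acts by periodicity. It preserves quasi-isomorphisms, including those between unbounded complexes. On a bounded complex, it is the Borel construction. Applying it to (\ref{eq:zigzag}) completes the proof.
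\end{proof}

Inverting $Q$ shows that the two Tate complexes are also quasi-isomorphic. So the Tate cohomology of an intravergent diagram, studied by Lipshitz and Sarkar \cite{LS}, can be computed from a transvergent one. Over $\FF_2$, the same proof compares the two kinds of symmetric diagrams of a $2$-periodic link.

\section{Discussion}\label{sec:disc}

\subsection{Filtrations}

The zigzag (\ref{eq:zigzag}) consists of maps of complexes with involution. It identifies the spectral sequences that first take homology with respect to $d$. It need not induce an isomorphism when one first takes homology with respect to $1+\tau$. For this reason we do not address \cite[Question 6.3]{CY} or \cite[Question 6.5]{LW}.

\subsection{Variants of Khovanov homology}

Proposition \ref{prop:contractible} and Lemma \ref{lem:germs} are purely topological. The algebra enters through Lemmas \ref{lem:key} and \ref{lem:phi}, whose proofs use that every vertex of the cube is a free module of rank one over the basepoint operators. Other theories would need a substitute for this step, which we have not established.

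\begin{quest}
Do Lemmas \ref{lem:key} and \ref{lem:phi} have analogs for $\mathfrak{gl}_N$ homology, or for odd Khovanov homology? Does Theorem \ref{thm:main} lift to the Khovanov stable homotopy type, or extend to tangles?
\end{quest}

\end{document}
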